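\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}[1]{\lfloor #1/2\rfloor}

\title[A Goldberg--Seymour theorem for hypergraphs]{A Goldberg--Seymour theorem for hypergraphs\\ with small triple codegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a hypergraph with bounded edge sizes and maximum degree $\Delta$. Pippenger and Spencer (1989) and Kahn (1996) showed that its chromatic index and list chromatic index are $(1+o(1))\Delta$ if every pair of vertices lies in $o(\Delta)$ edges. We determine both parameters asymptotically with no assumption on pairs. If every triple of vertices lies in at most $C\ge1$ edges, then both equal $(1+O((C/\Delta)^c))\max\{\Delta,\Gamma\}$, where $\Gamma$ is an odd-set density and $c>0$ depends only on the largest edge size. Kahn conjectured that the list chromatic index is asymptotic to the fractional chromatic index. Our result proves this whenever triple codegrees are $o(\Delta)$, and in particular for every $3$-uniform hypergraph without repeated edges.

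We deduce this from a general criterion for a fractional matching to be rounded to a full rainbow matching. The criterion also yields hypergraph versions of the bounds of Vizing and Shannon, a new bound for nearly perfect matchings, and a hypergraph version of the asymptotic Aharoni--Berger theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Hypergraphs in this paper may have repeated edges, and a hypergraph is \emph{$k$-bounded} if its edges have size at most $k$. We write $\Delta_j(H)$ for the largest number of edges of $H$ containing a set of $j$ vertices. Thus $\Delta(H):=\Delta_1(H)$ is the maximum degree, $\Delta_2(H)$ is the \emph{codegree} and $\Delta_3(H)$ is the \emph{triple codegree}. The fractional chromatic index, chromatic index and list chromatic index satisfy $\Delta(H)\le\chi'_f(H)\le\chi'(H)\le\chi'_\ell(H)$.

The R\"odl nibble shows that these four parameters are close together if the codegree is small. Pippenger and Spencer~\cite{PS} proved this for $\chi'$, and Kahn extended it to lists.

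\begin{theorem}[Kahn~\cite{Kahn96}]\label{thm:kahn}
For all $k$ and $\eps>0$ there is $\delta>0$ such that every $k$-bounded hypergraph $H$ with $\Delta(H)\le D$ and $\Delta_2(H)\le\delta D$ satisfies $\chi'_\ell(H)\le(1+\eps)D$.
\end{theorem}

The error terms here, and in the corresponding results on nearly perfect matchings, have been studied in detail~\cite{AKS,Vu}. Molloy and Reed~\cite{MR} showed that $\eps$ may be taken to be $\delta^{1/k}$ up to logarithmic factors. Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} went beyond the exponent $1/k$ for $\chi'$, and beyond the exponent $1/(k-1)$ for matchings. Gould and Kelly~\cite{GK} obtained further gains from the higher codegrees. None of these bounds is useful once $\Delta_2(H)$ has the same order as $D$.

In that range the maximum degree is no longer the only obstruction. For $S\subseteq V(H)$, every matching $M$ satisfies $\sum_{e\in M}\half{|e\cap S|}\le\half{|S|}$. Hence $\chi'_f(H)\ge\Gamma(H)$, where
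\[
\Gamma(H):=\max_{S\subseteq V(H),\ |S|\ge2}\ \frac{1}{\half{|S|}}\sum_{e\in E(H)}\half{|e\cap S|}.
\]
Sets of even size contribute at most $\Delta(H)$, so only the odd ones matter. For multigraphs, Goldberg and Seymour conjectured that there is essentially no further obstruction. This was proved asymptotically by Kahn~\cite{Kahn96b}, who also treated lists~\cite{Kahn00}, and is now known exactly.

\begin{theorem}[Chen, Jing and Zang~\cite{CJZ}]\label{thm:gs}
Every loopless multigraph $G$ satisfies $\chi'(G)\le\max\{\Delta(G)+1,\lceil\Gamma(G)\rceil\}$.
\end{theorem}

Kahn proposed a common extension of his results for multigraphs and for small codegrees.

\begin{conjecture}[Kahn~\cite{Kahn96}]\label{conj:kahn}
For fixed $k$, the $k$-bounded hypergraphs $H$ satisfy $\chi'_\ell(H)=(1+o(1))\chi'_f(H)$ as $\chi'_f(H)\to\infty$.
\end{conjecture}

The survey~\cite{survey} records $k=2$ as the only solved case, even with $\chi'$ in place of $\chi'_\ell$. Recent work on large codegrees has concerned the conjecture of Alon and Kim~\cite{AK}, which predicts the best bound on $\chi'$ in terms of $\Delta$ when edges pairwise share at most $t$ vertices. Frederickson, Hao and Kelly~\cite{FHK} made progress on it, and Qiao, Lu and Song~\cite{QLS} have announced a proof.

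\subsection{New results}
We show that pairs of large codegree create no obstruction other than $\Gamma$, up to a power-saving error.

\begin{theorem}\label{thm:colour}
For every $k\ge2$ there exist $c,K>0$ such that the following holds for all $W,C\ge1$. If $H$ is a $k$-bounded hypergraph with $\max\{\Delta(H),\Gamma(H)\}\le W$ and $\Delta_3(H)\le C$, then
\[
\chi'_\ell(H)\le W+KW(C/W)^c .
\]
In particular, Conjecture~\ref{conj:kahn} holds for hypergraphs with $\Delta_3(H)=o(\Delta(H))$, and for these each of $\chi'_f(H)$, $\chi'(H)$ and $\chi'_\ell(H)$ equals $(1+o(1))\max\{\Delta(H),\Gamma(H)\}$.
\end{theorem}

There is no restriction on the number of vertices. The theorem contains Theorem~\ref{thm:kahn} (see Corollary~\ref{cor:vizing}) as well as Kahn's list colouring theorem for multigraphs~\cite{Kahn00}. The closest earlier result that we know of is due to Kahn and Kayll~\cite{KK}. They rounded fractional \emph{covers} in which triples have small weight and the weights of pairs satisfy a matching polytope condition.

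Triples cannot be replaced by larger sets in Theorem~\ref{thm:colour}. The Fano plane with each line repeated $D/3$ times has $\Delta=D$, $\Delta_4=0$ and $\Gamma\le3D/2$, but $\chi'=7D/3$. We make no claim about Conjecture~\ref{conj:kahn} when $\Delta_3(H)$ has the same order as $\Delta(H)$. Our exponent $c$ is small, so the bounds of~\cite{MR,KKMO,GK} remain stronger when $\Delta_2(H)$ is very small.

Theorem~\ref{thm:colour} is a special case of a result on rainbow matchings. Suppose that $E(H)$ is partitioned into \emph{classes}. A \emph{full rainbow matching} is a matching with exactly one edge in each class. Call a weighting $x\colon E(H)\to\mathbb R_{\ge0}$ \emph{admissible} if, for all $v\in V(H)$ and $S\subseteq V(H)$,
\begin{equation}\label{eq:adm}
\sum_{e\ni v}x_e\le1\qquad\text{and}\qquad\sum_{e\in E(H)}x_e\half{|e\cap S|}\le\half{|S|}.
\end{equation}
Every convex combination of matchings is admissible. For graphs, the converse is Edmonds' matching polytope theorem~\cite{Ed}.

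\begin{theorem}\label{thm:main}
For every $k\ge2$ there exist $c,\delta_0\in(0,1)$ such that the following holds for $0<\delta\le\delta_0$. Let $H$ be a $k$-bounded hypergraph whose edges are partitioned into classes, and let $x$ be an admissible weighting such that
\begin{itemize}
\item[(i)] each class has total weight at least $1+\delta^c$;
\item[(ii)] the edges containing any three given vertices have total weight at most $\delta$;
\item[(iii)] the edges of any given class containing any given vertex have total weight at most $\delta$.
\end{itemize}
Then $H$ has a full rainbow matching.
\end{theorem}

Condition (iii) cannot be omitted. Gao, Ramadurai, Wanless and Wormald~\cite{GRWW} found forests with no full rainbow matching in which every class has about $2\Delta$ edges.

\subsection{Corollaries}
In this subsection, $c>0$ and the implicit constants depend only on $k$.

\subsubsection{Chromatic index of $3$-uniform hypergraphs}
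If $H$ is $3$-bounded and has no repeated edges, then $\Delta_3(H)\le1$. So Theorem~\ref{thm:colour} applies without any codegree hypothesis.

\begin{corollary}\label{cor:three}
Let $H$ be a $3$-bounded hypergraph without repeated edges, and let $W:=\max\{\Delta(H),\Gamma(H)\}$. Then
$W\le\chi'_f(H)\le\chi'(H)\le\chi'_\ell(H)\le W+O(W^{1-c})$.
\end{corollary}

The same conclusion holds for $k$-bounded hypergraphs in which any two edges share at most two vertices.

\subsubsection{The bounds of Vizing and Shannon, and nearly perfect matchings}
A multigraph with maximum degree $D$ and multiplicity $C_2$ has chromatic index at most $D+C_2$ by Vizing's theorem, and at most $3D/2$ by Shannon's theorem. Both bounds extend to hypergraphs.

\begin{corollary}\label{cor:vizing}
Let $H$ be a $k$-bounded hypergraph with $\Delta(H)\le D$, $\Delta_2(H)\le C_2$ and $\Delta_3(H)\le C$, where $C,D\ge1$. Then
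\[
\chi'_\ell(H)\le D+\min\{C_2,D/2\}+O\big(D(C/D)^c\big).
\]
If $H$ is also $k$-uniform and $D$-regular on $N$ vertices, then it has a matching which leaves at most $NC_2/D+O(N(C/D)^c)$ vertices uncovered.
\end{corollary}

So once the triple codegree is small enough, the loss caused by the codegree is linear in $C_2/D$, in place of the fractional powers of $C_2/D$ in~\cite{Vu,MR,KKMO,GK}. The term $\min\{C_2,D/2\}$ is best possible. Indeed, for odd $s\ge3$, take $C_2$ copies of each edge of $K_s$ and add $k-2$ new vertices to each copy. Then $D=(s-1)C_2$, $\Delta_3\le1$ and $\chi'=D+C_2$.

\subsubsection{Rainbow matchings}
Aharoni and Berger conjectured that any $n$ matchings of size $n+1$ in a bipartite multigraph have a full rainbow matching. Pokrovskiy~\cite{Pok} proved this for matchings of size $(1+o(1))n$, and Munh\'a Correia, Pokrovskiy and Sudakov~\cite{MCPS} did so in arbitrary multigraphs. Their statement extends to hypergraphs as follows.

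\begin{corollary}\label{cor:rainbow}
For every $k\ge2$ there exist $c,\delta_0>0$ such that the following holds whenever $1\le C\le\delta_0n$. Let $H$ be a $k$-bounded hypergraph with $\Delta_3(H)\le C$ whose edges are partitioned into $n$ classes. If each class is a matching of size at least $n+n(C/n)^c$, then $H$ has a full rainbow matching.
\end{corollary}

\subsection{Organisation of the paper}
Sections~\ref{sec:notation} and~\ref{sec:prelim} contain notation and tools, and Section~\ref{sec:outline} describes the argument informally. The main step is the Merging lemma, which we prove in Section~\ref{sec:merge}. In Section~\ref{sec:main} we iterate it to obtain Theorem~\ref{thm:main}. In Section~\ref{sec:colour} we derive a version of Theorem~\ref{thm:colour} with local list sizes, and then the corollaries.

\section{Notation}\label{sec:notation}

All hypergraphs are finite and have non-empty edges. Copies of a repeated edge count as distinct edges. An edge-colouring is \emph{proper} if each colour class is a matching. We write $a=b\pm d$ for $|a-b|\le d$. Constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$.

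\section{Preliminaries}\label{sec:prelim}

\subsection{Probabilistic tools}

\begin{lemma}[McDiarmid's inequality~\cite{McD}]\label{lem:mcd}
Let $X$ be a function of finitely many independent random variables. Suppose that changing the $i$th variable changes $X$ by at most $c_i$. Then
$\mathbb P(|X-\mathbb EX|>t)\le2\exp(-2t^2/\sum_ic_i^2)$.
\end{lemma}

\begin{lemma}[Local lemma, see~\cite{AS}]\label{lem:lll}
Consider finitely many events, each of probability at most $p$ and each mutually independent of all but at most $d$ of the others. If $ep(d+1)\le1$, then with positive probability none of them occurs.
\end{lemma}

\subsection{Rounding weights}

\begin{lemma}[Beck and Fiala~\cite{BF}]\label{lem:bf}
Let $\mathcal S$ be a family of subsets of a finite set $I$ such that each element of $I$ lies in at most $b$ members of $\mathcal S$. For every $z\in\mathbb R_{\ge0}^I$ there are integers $n_i\in\{\lfloor z_i\rfloor,\lceil z_i\rceil\}$ such that $|\sum_{i\in S}(n_i-z_i)|\le b$ for all $S\in\mathcal S$.
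\end{lemma}

\subsection{Rainbow matchings in hypergraphs with small codegrees}
The nibble enters only through the next result. It is the case of~\cite[Theorem~1.16]{DP} with no forbidden submatchings, in which each class is regarded as an additional vertex.

\begin{theorem}[Delcourt and Postle~\cite{DP}]\label{thm:dp}
For every $k\ge2$ there exist $\alpha>0$ and $D_0$ such that the following holds for $D\ge D_0$. Let $H$ be a $k$-bounded hypergraph with $\Delta(H)\le D$ and $\Delta_2(H)\le D^{1/2}$ whose edges are partitioned into classes. Suppose that each class has at least $D+D^{1-\alpha}$ edges, and that each vertex lies in at most $D^{1/2}$ edges of each class. Then $H$ has a full rainbow matching.
\end{theorem}

We need a weighted form.

\begin{lemma}\label{lem:weighted}
For every $k\ge2$ there exist $a\in(0,1/2]$ and $\zeta_0>0$ such that the following holds for $0<\zeta\le\zeta_0$. Let $H$ be a $k$-bounded hypergraph whose edges have non-negative weights and are partitioned into classes. Suppose that
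\begin{itemize}
\item each class has total weight at least $1+\zeta^a$;
\item the edges containing any given vertex have total weight at most $1$;
\item the edges containing any two given vertices have total weight at most $\zeta$, as do the edges of any given class containing any given vertex.
\end{itemize}
Then $H$ has a full rainbow matching.
\end{lemma}

\begin{proof}
Let $\alpha$ be as in Theorem~\ref{thm:dp} and put $a:=\min\{\alpha,1\}/2$. Each edge lies in at most $1+2k+\binom k2\le k^3$ of the edge sets named in the hypotheses. Apply Lemma~\ref{lem:bf} to these sets and to the weights divided by $\zeta$, and replace each edge $e$ by $n_e$ copies. Let $D:=\lceil1/\zeta\rceil+k^3$.

In the resulting hypergraph all degrees are at most $D$. All codegrees, and all degrees within a class, are at most $1+k^3\le D^{1/2}$. Each class has at least $\zeta^{-1}+\zeta^{a-1}-k^3\ge D+D^{1-\alpha}$ edges, provided that $\zeta_0$ is small. So Theorem~\ref{thm:dp} applies.
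\end{proof}

\section{An outline of our method}\label{sec:outline}

Lemma~\ref{lem:weighted} proves Theorem~\ref{thm:main} when all pairs of vertices have small weight. To deal with \emph{heavy} pairs, we look for a partition of $V(H)$ into parts of size one or two, together with a reweighting of the edges, such that Lemma~\ref{lem:weighted} applies after the parts are contracted. Grouping vertices along a random matching in this way goes back to Kahn and Kayll~\cite{KK}, who used hard-core distributions.

\medskip\noindent\textbf{Layers.}
By~\eqref{eq:adm} and Theorem~\ref{thm:gs}, the weights of the heavy pairs are approximately the average of $q$ matchings, where $q$ is a small power of $1/\delta$. Each matching defines a partition of $V(H)$, which we call a \emph{layer}. We call its parts \emph{tokens}. Every edge of $H$ is cut into heavy pairs and single vertices, and its weight is spread over all ways of choosing a token for each piece. Each token then carries weight at most about $1/q$, and any two tokens together carry weight much less than $1/q^2$.

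\medskip\noindent\textbf{Merging layers.}
We halve the number of layers until only one is left. The tokens of two layers overlap along paths and cycles. We cut these into short segments and keep a random one of the two layers on each segment. This is the swap rounding of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}, and a similar procedure was used for equi-$n$-squares in~\cite{CCHMP}. An edge survives if all of its tokens do, and its weight is then divided by its survival probability. The local lemma lets us keep all relevant total weights close to their expectations.

\medskip\noindent\textbf{Spare tokens.}
The main difficulty is that two tokens of one edge may be close together on a path, so that they rarely or never survive together. We cannot discard such edges, since a class may consist of nothing else. However, only a little weight has this problem \emph{at any given vertex}. We therefore give each vertex a \emph{spare token}, which always survives, and move the offending tokens onto spare ones. At the end, the weight on a spare token is charged to whichever part contains its vertex.

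\section{Merging layers}\label{sec:merge}

Throughout this section and the next, $k\ge2$ is fixed, $\gamma>0$ is sufficiently small in terms of $k$, and
\[
\delta:=\gamma^{50k}.
\]
We also fix $0<\eps\le1/2$ and a $k$-bounded hypergraph $H$ whose edges are partitioned into classes.

\subsection{Systems of layers}
A \emph{token} $\tau$ is an object equipped with a set of one or two vertices of $H$, called its \emph{support}. Different tokens may have the same support.

\begin{defn}
A \emph{system of order $q$} consists of the following.
\begin{itemize}
\item A family of $q$ disjoint sets of tokens, called \emph{layers}. Tokens in the same layer have disjoint supports. The tokens in the layers are called \emph{ordinary}.
\item For each $v\in V(H)$, one further token $\sigma_v$ with support $\{v\}$. These tokens are called \emph{spare}.
\item A finite multiset of \emph{placements}. A placement $P$ is a set of tokens whose supports partition a specified edge $e(P)$ of $H$. It has a weight $w_P\ge\delta$, and it belongs to the class of $e(P)$.
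\end{itemize}
\end{defn}

Put $s(\tau):=1/q$ if $\tau$ is ordinary and $s(\tau):=1$ if $\tau$ is spare. We write $w(\tau)$ for the total weight of the placements containing $\tau$, and $w(\tau,\tau')$ for the total weight of those containing both $\tau$ and $\tau'$.

\begin{defn}
A system of order $q$ is \emph{$(\eta,\beta)$-good} if the following hold.
\begin{itemize}
\item[(G1)] The placements in each class have total weight $1+\eps\pm\eta$.
\item[(G2)] We have $w(\tau)\le(1+\eta)/q$ for each ordinary token $\tau$, and $w(\sigma_v)\le\eta$ for each vertex $v$.
\item[(G3)] We have $w(\tau,\tau')\le(1+\eta)\gamma^5s(\tau)s(\tau')$ for all distinct tokens $\tau,\tau'$ of which at least one is ordinary.
\item[(G4)] The placements whose edge contains any three given vertices have total weight at most $\beta$, as do the placements in any given class whose edge contains any given vertex.
\end{itemize}
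\end{defn}

The tokens of a placement have disjoint supports. So (G4) implies that the placements containing three given tokens have total weight at most $\beta$. The same bound holds for the placements in a given class which contain a given token.

\subsection{The Merging lemma and its analysis}

\begin{lemma}[Merging lemma]\label{lem:merge}
Let $q\le2\gamma^{-9}$ be even, let $0\le\eta\le1/10$ and let $\beta\le\gamma^{60}$. If there is an $(\eta,\beta)$-good system of order $q$, then there is an $(\eta+5\gamma,3^k\beta)$-good system of order $q/2$.
\end{lemma}

\begin{proof}
Split the layers into $q/2$ pairs, and in each pair call one layer red and the other blue. Define a graph $J$ on the ordinary tokens by joining two tokens if they lie in the two layers of a pair and their supports intersect. Supports have size at most two, so $J$ has maximum degree at most two. All distances below are measured in $J$.

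Let $\ell:=\lceil4/\gamma\rceil$. Call two distinct ordinary tokens \emph{close} if they are at distance at most $2\ell+2$. Each token is close to at most $L:=4\ell+4\le17/\gamma$ others.

\medskip\noindent\textbf{Step 1.} \emph{Choosing the surviving tokens.}
Independently for each ordinary token, choose a uniformly random \emph{priority} in $[0,1]$ and a uniformly random \emph{mark} in $\{\text{red},\text{blue}\}$. We treat these two choices as one random variable. The \emph{leader} of $\tau$ is the token of least priority within distance $\ell$ of $\tau$, with ties broken in a fixed order. An ordinary token $\tau$ \emph{survives} if
\begin{itemize}
\item all its neighbours in $J$ have the same leader as $\tau$, and
\item the mark of this leader is the colour of the layer of $\tau$.
\end{itemize}
Adjacent tokens lie in layers of different colours, so they cannot both survive. Hence the survivors from each pair of layers have disjoint supports. They will form one layer of the new system.

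Let $p_\tau$ be the probability that $\tau$ survives. In a path or a cycle, the balls of radius $\ell$ around two adjacent vertices have a symmetric difference of size at most two. If it is non-empty, then their union has size at least $\ell$. So two adjacent tokens have different leaders with probability at most $2/\ell$. As marks are independent of priorities,
\begin{equation}\label{eq:p}
p_\tau\ge\tfrac12(1-4/\ell)\ge\tfrac12(1-\gamma).
\end{equation}
Put $\xi_\tau:=1/p_\tau$ if $\tau$ survives and $\xi_\tau:=0$ otherwise. For spare tokens put $\xi_\tau:=1$. Then $\mathbb E\xi_\tau=1$ and $0\le\xi_\tau\le3$ for every token.

For ordinary $\tau$, the value $\xi_\tau$ depends only on the variables within distance $\ell+1$ of $\tau$. Thus it depends on at most $L$ variables, and each variable affects at most $L$ of the $\xi_\tau$. Moreover, the $\xi_\tau$ are mutually independent over any set of tokens no two of which are close.

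\medskip\noindent\textbf{Step 2.} \emph{Moving weight to spare tokens.}
We modify the placements in a way which does not depend on the random choices. In each placement $P$, simultaneously replace every ordinary token that is close to another token of $P$ by the spare tokens of the vertices in its support. The edge and the weight of $P$ are unchanged. So (G1) and (G4) are unaffected, and neither $w(\tau)$ nor $w(\tau,\tau')$ increases for ordinary $\tau,\tau'$.

If a placement gains $\sigma_v$, then it contained a close pair $\tau',\tau''$ with $v$ in the support of $\tau'$. There are at most $qL$ such pairs, since each layer has at most one token whose support contains $v$. By (G3), $w(\sigma_v)$ increases by at most
\[
qL\cdot2\gamma^5/q^2\le34\gamma^4\le\gamma .
\]

Now suppose that a placement gains $\sigma_v$ and keeps an ordinary token $\tau$. Both $\tau'$ and $\tau''$ were replaced, so $\tau,\tau',\tau''$ are three distinct tokens of the original placement. By (G4), $w(\tau,\sigma_v)$ increases by at most
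\[
qL\beta\le34\gamma^{50}\le\gamma^6/q .
\]
Hence the modified system is $(\eta+\gamma,\beta)$-good. From now on, $w$ refers to this system. None of its placements contains two close tokens.

\medskip\noindent\textbf{Step 3.} \emph{Concentration.}
By a \emph{test} we mean a class, a single token, or a pair of distinct tokens at least one of which is ordinary. For a class, let $T:=\emptyset$ and let $\mathcal Q$ be the multiset of placements in the class. For any other test, let $T$ be its set of tokens and let $\mathcal Q$ be the multiset of placements containing $T$. Let $w(\mathcal Q)$ be the total weight of $\mathcal Q$, and ignore tests for which $\mathcal Q$ is empty. To each test we associate
\[
X:=\sum_{P\in\mathcal Q}w_P\prod_{\tau\in P\setminus T}\xi_\tau .
\]
By Step~2 the factors of each product are independent, so $\mathbb EX=w(\mathcal Q)$.

Suppose that, for each ordinary $\tau\notin T$, the members of $\mathcal Q$ containing $\tau$ have total weight at most $\kappa$. Consider the variable attached to an ordinary token $\pi$. Changing it changes $X$ by at most
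\[
c_\pi:=3^k\sum_\tau\ \sum_{P\in\mathcal Q:\ \tau\in P}w_P,
\]
where $\tau$ runs over the ordinary tokens outside $T$ which are within distance $\ell+1$ of $\pi$. We have $c_\pi\le3^kL\kappa$ and $\sum_\pi c_\pi\le3^kkL\,w(\mathcal Q)$. As $L\le17/\gamma$, Lemma~\ref{lem:mcd} gives
\begin{equation}\label{eq:conc}
\mathbb P\big(|X-w(\mathcal Q)|>t\big)\le2\exp\Big(-\Omega\Big(\frac{\gamma^2t^2}{\kappa\,w(\mathcal Q)}\Big)\Big).
\end{equation}
We choose $t$ as in the following table. The bounds on $w(\mathcal Q)$ and $\kappa$ come from (G1)--(G4).
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c|c}
\text{test}&\text{bound on }w(\mathcal Q)&\kappa&t\\ \hline
\text{a class}&2&\gamma^{60}&\gamma\\
\text{an ordinary token}&2/q&2\gamma^5/q^2&\gamma/q\\
\text{a spare token}&1&2\gamma^5&\gamma\\
\text{a pair }\tau,\tau'&1&\gamma^{60}&\gamma^6s(\tau)s(\tau')
\end{array}
\]
In the last row, $t\ge\gamma^6/q^2\ge\gamma^{24}/4$. So in every row $\gamma^2t^2/(\kappa\,w(\mathcal Q))=\Omega(1/\gamma)$. By~\eqref{eq:conc}, each of the bad events $|X-w(\mathcal Q)|>t$ has probability $\exp(-\Omega(1/\gamma))$.

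Every placement has weight at least $\delta$. So a test involves at most $2/\delta$ placements, and its bad event depends on at most $2kL/\delta$ variables. Conversely, a variable affects at most $L$ tokens. These lie in at most $2L/\delta$ placements, and each placement is involved in at most $1+k+\binom k2\le k^2$ tests. Thus each bad event is mutually independent of all but at most
\[
4k^3L^2\delta^{-2}=\gamma^{-O(1)}
\]
others. By Lemma~\ref{lem:lll}, we may fix an outcome in which no bad event occurs.

\medskip\noindent\textbf{Step 4.} \emph{The new system.}
Take the $q/2$ layers of survivors from Step~1. Give each placement $P$ the weight
\[
w'_P:=w_P\prod_{\tau\in P}\xi_\tau,
\]
and delete it if $w'_P=0$. The remaining placements contain only spare and surviving tokens, and they satisfy $\delta\le w_P\le w'_P\le3^kw_P$. So we have a system of order $q/2$ which satisfies (G4) with $3^k\beta$ in place of $\beta$. Let $s'$ be the analogue of $s$ for this system.

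For each test, the new total weight of $\mathcal Q$ is $X\prod_{\tau\in T}\xi_\tau$. In particular, each class has weight $1+\eps\pm(\eta+2\gamma)$, and each spare token has weight at most $\eta+2\gamma$.

By~\eqref{eq:p}, every token of the new system satisfies $\xi_\tau s(\tau)\le s'(\tau)/(1-\gamma)$. Hence, for an ordinary token $\tau$ and any other token $\tau'$,
\[
w'(\tau)\le\frac{1+\eta+2\gamma}{1-\gamma}\,s'(\tau)
\qquad\text{and}\qquad
w'(\tau,\tau')\le\frac{1+\eta+2\gamma}{(1-\gamma)^2}\,\gamma^5s'(\tau)s'(\tau').
\]
Since $\eta\le1/10$ and $\gamma$ is small, both fractions are at most $1+\eta+5\gamma$. This proves (G1)--(G3) for the new system.
\end{proof}

\section{Using layers to find rainbow matchings}\label{sec:main}

\subsection{The initial system}
The next lemma is the only place where the second inequality in~\eqref{eq:adm} is used.

\begin{lemma}\label{lem:initial}
Let $x$ be an admissible weighting of $H$ which satisfies (ii) and (iii) of Theorem~\ref{thm:main}, and in which every class has weight exactly $1+\eps$. Let $q$ be the power of two with $\gamma^{-9}\le q<2\gamma^{-9}$. Then there is a $(3\gamma,2k^3\delta)$-good system of order $q$.
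\end{lemma}

\begin{proof}
We may delete the edges of weight zero. Call a pair of vertices \emph{heavy} if the edges containing it have total weight at least $\gamma^7$. Each vertex lies in at most $k\gamma^{-7}\le\gamma q$ heavy pairs.

Partition each edge $e$ into \emph{blocks} as follows. A heavy pair contained in $e$ is a block of $e$ if it is disjoint from all other heavy pairs contained in $e$. Every remaining vertex of $e$ forms a block on its own. Let $y(B)$ be the total weight of the edges having $B$ as a block. For distinct $B,B'$, let $y(B,B')$ be the total weight of the edges having both as blocks. We claim that
\begin{equation}\label{eq:blocks}
y(B,B')\le
\begin{cases}
\gamma^7&\text{if }|B|=|B'|=1,\\
\delta&\text{otherwise.}
\end{cases}
\end{equation}
The second case follows from (ii), because distinct blocks of an edge are disjoint. For the first case, let $B=\{u\}$ and $B'=\{v\}$. The bound is clear if $\{u,v\}$ is not heavy. If it is heavy, then every edge counted by $y(B,B')$ contains a third vertex which forms a heavy pair with $u$ or with $v$. So (ii) gives $y(B,B')\le2k\gamma^{-7}\delta\le\gamma^7$, which proves~\eqref{eq:blocks}.

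Let $G$ be the multigraph on $V(H)$ in which each heavy pair $B$ has multiplicity
\[
m(B):=\lceil(1-2\gamma)q\,y(B)\rceil .
\]
At each vertex, rounding up adds at most $\gamma q$ to the degree. So the first inequality in~\eqref{eq:adm} gives
\begin{equation}\label{eq:degG}
d_G(v)\le(1-2\gamma)q\big(1-y(\{v\})\big)+\gamma q\le(1-\gamma)q .
\end{equation}
Now let $S\subseteq V(H)$ with $|S|\ge2$. An edge $e$ has at most $\half{|e\cap S|}$ blocks of size two inside $S$. By the second inequality in~\eqref{eq:adm}, and since $|S|\le3\half{|S|}$, the number of edges of $G$ inside $S$ is at most
\[
(1-2\gamma)q\half{|S|}+\gamma q|S|/2\le q\half{|S|}.
\]
Thus $\Gamma(G)\le q$ and $\Delta(G)\le q-1$. By Theorem~\ref{thm:gs}, $G$ has a proper edge-colouring with $q$ colours. (In view of the slack in~\eqref{eq:degG}, the earlier approximate result of Scheide~\cite{Sch} would suffice.)

Each colour gives a layer. It contains a token with support $B$ for each edge $B$ of that colour, and a token with support $\{v\}$ for each vertex $v$ missed by that colour. A heavy pair $B$ is then the support of $m(B)$ ordinary tokens. By~\eqref{eq:degG}, the number of ordinary tokens with support $\{v\}$ is
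\begin{equation}\label{eq:singles}
m(\{v\}):=q-d_G(v)\ge(1-2\gamma)q\,y(\{v\})+\gamma q .
\end{equation}

For each edge $e$, consider all ways of choosing, for every block $B$ of $e$, one ordinary token with support $B$. Each way gives a placement of $e$, to which we assign the provisional weight $x_e/\prod_Bm(B)$. The provisional weights of the placements of $e$ sum to $x_e$. So every class has weight $1+\eps$, and the sums in (G4) are at most $\delta$. Spare tokens are not used. If $\tau$ and $\tau'$ are distinct ordinary tokens with supports $B$ and $B'$, then either they lie in no common placement or $B\ne B'$. The definition of $m$, together with \eqref{eq:blocks} and~\eqref{eq:singles}, gives
\[
w(\tau)\le\frac1{(1-2\gamma)q}
\qquad\text{and}\qquad
w(\tau,\tau')\le\max\Big\{\frac{\gamma^7}{(\gamma q)^2},\ \delta\Big\}=\frac{\gamma^5}{q^2}.
\]

It remains to ensure that all weights are at least $\delta$. Each placement occurs in at most $1+2k+\binom k2+\binom k3\le k^3$ of the sums in (G1)--(G4). By Lemma~\ref{lem:bf}, we can round the provisional weights to non-negative integer multiples of $\delta$ so that each of these sums changes by at most $k^3\delta$. Delete the placements whose weight becomes zero. Since $k^3\delta\le\gamma^6/q^2$, the resulting system is $(3\gamma,2k^3\delta)$-good.
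\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $a$ be as in Lemma~\ref{lem:weighted}, let $c:=a/(200k)$, and let $\delta_0$ be sufficiently small in terms of $k$. Put
\[
\gamma:=\delta^{1/(50k)},\qquad\eps:=\delta^c=\gamma^{a/4},\qquad\eta:=\gamma^{1/2}.
\]
As $a\le1/2$, we have $\eta\le\eps^4$. Decreasing weights preserves admissibility, (ii) and (iii). So we may assume that every class has weight exactly $1+\eps$.

Start with the system of order $q=2^r$ given by Lemma~\ref{lem:initial}, and apply Lemma~\ref{lem:merge} $r$ times. This is possible because $r=O(\log(1/\gamma))$, and so
\[
3\gamma+5r\gamma\le\eta\le\tfrac1{10}
\qquad\text{and}\qquad
3^{kr}\cdot2k^3\delta\le2k^3q^{2k}\delta=O(\gamma^{32k}),
\]
where the last quantity is at most $\gamma^{60}$. We obtain an $(\eta,\gamma^{60})$-good system of order $1$.

Partition $V(H)$ into \emph{parts}, namely the supports of the tokens in the single layer and a singleton for each remaining vertex. Let $H^*$ be the following $k$-bounded hypergraph whose vertices are the parts. For each placement $P$ it has an edge $P^*$, consisting of all parts which meet $e(P)$. We give $P^*$ the weight and the class of $P$.

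Suppose that a part $Z$ belongs to $P^*$. Then $P$ contains either the ordinary token with support $Z$ or a spare token $\sigma_v$ with $v\in Z$. Since $|Z|\le2$, (G2)--(G4) give the following bounds in $H^*$.
\begin{itemize}
\item The edges containing a given part have total weight at most $(1+\eta)+2\eta=1+3\eta$.
\item The edges containing two given parts have total weight at most $2\gamma^5+4\eta\le5\eta$.
\item The edges of a given class containing a given part have total weight at most $2\gamma^{60}\le5\eta$.
\end{itemize}
Divide all weights by $1+3\eta$ and let $\zeta:=5\eta$. We have $\zeta^a\le5\eps^2\le\eps/2$. So by (G1), every class now has weight at least
\[
\frac{1+\eps-\eta}{1+3\eta}\ge1+\frac\eps2\ge1+\zeta^a .
\]
By Lemma~\ref{lem:weighted}, $H^*$ has a full rainbow matching. If $P_1^*$ and $P_2^*$ are disjoint, then so are $e(P_1)$ and $e(P_2)$. The corresponding edges of $H$ therefore form a full rainbow matching. \qed

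\section{Chromatic index of hypergraphs with small triple codegree}\label{sec:colour}

Theorem~\ref{thm:main} allows the weights to vary widely. So we can let the size of each list depend on the edge, in the spirit of the local theorems of Bonamy, Delcourt, Lang and Postle~\cite{BDLP}.

\begin{theorem}\label{thm:local}
Let $k,c,\delta_0$ be as in Theorem~\ref{thm:main}, and let $0<\delta\le\delta_0$. Let $x$ be an admissible weighting of a $k$-bounded hypergraph $H$ such that $0<x_e\le\delta$ for every edge $e$, and such that the edges containing any three given vertices have total weight at most $\delta$. If each edge $e$ has a list of at least $(1+\delta^c)/x_e$ colours, then $H$ has a proper edge-colouring from these lists.
\end{theorem}

\begin{proof}
We may assume that the lists are finite. Let $\Lambda$ be their union. Define a hypergraph $H'$ on $V(H)\times\Lambda$ as follows. For each edge $e$ of $H$ and each colour $\lambda$ in its list, $H'$ has an edge $e\times\{\lambda\}$ of weight $x_e$. The edges which come from the same $e$ form a class. A full rainbow matching of $H'$ is precisely a colouring of the required kind.

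The first inequality in~\eqref{eq:adm} and conditions (i) and (ii) of Theorem~\ref{thm:main} are immediate. Condition (iii) holds because every class is a matching and $x_e\le\delta$. Finally, let $S\subseteq V(H')$ and put $S_\lambda:=\{v:(v,\lambda)\in S\}$. The left-hand side of the second inequality in~\eqref{eq:adm} for $H'$ is at most
\[
\sum_{\lambda\in\Lambda}\ \sum_{e\in E(H)}x_e\half{|e\cap S_\lambda|}\le\sum_{\lambda\in\Lambda}\half{|S_\lambda|}\le\half{|S|}.
\]
So Theorem~\ref{thm:main} applies to $H'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colour}]
Let $c,\delta_0$ be as in Theorem~\ref{thm:main}, and put $K:=k\delta_0^{-c}\ge2$ and $\delta:=C/W$. If $\delta>\delta_0$, then greedy colouring gives $\chi'_\ell(H)\le k\Delta(H)\le K\delta^cW$.

Suppose that $\delta\le\delta_0$. The constant weighting $x_e:=1/W$ is admissible, since $\max\{\Delta(H),\Gamma(H)\}\le W$. It satisfies the other hypotheses of Theorem~\ref{thm:local} because $C\ge\max\{\Delta_3(H),1\}$. As $\delta^cW\ge\delta W\ge1$, we obtain
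\[
\chi'_\ell(H)\le\lceil(1+\delta^c)W\rceil\le W+2\delta^cW .
\]
The last assertion of the theorem follows from $\max\{\Delta(H),\Gamma(H)\}\le\chi'_f(H)\le\chi'(H)\le\chi'_\ell(H)$.
\end{proof}

Corollary~\ref{cor:three} is the case $k=3$ and $C=1$.

\begin{proof}[Proof of Corollary~\ref{cor:vizing}]
For a set $S$ of $s\ge2$ vertices,
\[
\sum_{e\in E(H)}\half{|e\cap S|}\le\min\Big\{\frac{sD}2,\ \binom s2C_2\Big\}.
\]
So an even set contributes at most $D$ to the maximum defining $\Gamma(H)$. An odd set contributes at most $\min\{D+D/(s-1),\,sC_2\}$, which is at most $3D/2$. It is also at most $D+C_2$: use the first term if $(s-1)C_2\ge D$, and the second term otherwise. Thus we may apply Theorem~\ref{thm:colour} with $W:=D+\min\{C_2,D/2\}$, and this gives the first statement.

If $H$ is $k$-uniform and $D$-regular, then it has $ND/k$ edges. The largest colour class of an optimal edge-colouring therefore covers at least $ND/\chi'(H)\ge N-N(\chi'(H)-D)/D$ vertices. This gives the second statement.
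\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rainbow}]
The constant weighting $x_e:=1/n$ is the average of the $n$ matchings, so it is admissible. Conditions (i)--(iii) of Theorem~\ref{thm:main} hold with $\delta:=C/n$.
\end{proof}

\end{document}
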